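\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The stiffness jump at the Nishimori point]{The jump of the helicity modulus at the Nishimori point of the two dimensional XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

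\begin{abstract}
We study the XY and Villain models on $\Z^2$ with quenched random phase shifts, along the Nishimori line. Without disorder, the helicity modulus $\kappa$ is expected to drop from $2/\pi$ to $0$ at the Berezinskii--Kosterlitz--Thouless transition. With disorder, renormalization group arguments predict a transition driven by frozen vortices, which on the Nishimori line corresponds to a jump of size $8/\pi$. We prove that, for every smooth, positive and symmetric density of the phase shifts,
$$\kappa\in\{0\}\cup[8/\pi,\infty),$$
and that the averaged spin correlations decay exponentially when $\kappa=0$. For both models we deduce that $\kappa$ is discontinuous at the Nishimori point, with a jump of at least $8/\pi$. The constant is optimal: for the Villain model the jump converges to $8/\pi$ when the vortex fugacity tends to zero.
\end{abstract}

\maketitle
\tableofcontents

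\section{Introduction}

A planar system with a continuous symmetry has no spontaneous magnetization, but it may still resist a slow twist of its spins. This resistance is measured by the \emph{helicity modulus}, or stiffness. A central prediction of the theory of Berezinskii, Kosterlitz and Thouless, due to Nelson and Kosterlitz \cite{NK}, is that the stiffness does not vanish continuously. In units of the temperature, it should jump from $2/\pi$ to zero, whatever the microscopic details.

\medskip

It is natural to ask what becomes of this law in an inhomogeneous medium. The standard model for the question is the XY model with \emph{random phase shifts}, which describes for instance Josephson arrays with positional disorder. It was analyzed by Rubinstein, Shraiman and Nelson \cite{RSN}, and their phase diagram was later corrected in \cite{CF,NSKL,Tang,CLD}. In the resulting picture, the disorder creates a logarithmically correlated potential for the vortices. At low temperature the stiffness is lost when vortices appear at the extreme points of that potential, which should happen when the \emph{renormalized} variance of the shifts reaches $\pi/8$. This picture is not rigorous, and even the existence of an ordered phase has been disputed \cite{Kor,MW}.

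\medskip

The model is frustrated, so that the correlation inequalities on which much of the rigorous theory of the pure model rests are not available. There is however a curve in the phase diagram, the \emph{Nishimori line} \cite{ON}, on which the law of the shifts matches the Gibbs weight. It meets the phase boundary at the \emph{Nishimori point}. On this line the Gibbs measure is the posterior law in the problem of recovering angles from noisy measurements of their differences \cite{AMMSS}. The line also arises in the decoding of quantum memories, see e.g.\ \cite{VL}. The closest rigorous results that we know of are the following.
\begin{itemize}
\item In dimension $d\ge3$ there is long range order at weak disorder \cite{AMMSS,GS}.
\item In dimension two there is no long range order \cite{AMMSS}.
\end{itemize}
They do not address the nature of the planar transition. Monte Carlo simulations \cite{APV} have been interpreted as showing that the magnetic critical behavior at the Nishimori point is that of the pure model.

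\medskip

In the present paper we prove that the stiffness is discontinuous at the Nishimori point. The jump is at least $8/\pi$, which is four times the Nelson--Kosterlitz value and is the value given by the frozen vortex picture. This bound requires no smallness assumption.

\section{Model and results}

We write $(x,i)$ for the edge of $\Z^2$ going from $x$ to $x+\mathbf e_i$, and we label plaquettes by their lower left corner. A \emph{form} is a real function on the edges. For a function $\theta$ on the vertices and a form $a$ we set
\begin{equation}\begin{split}
\dd\theta(x,i)&:=\theta(x+\mathbf e_i)-\theta(x),\\
\dd a(x)&:=a(x,1)+a(x+\mathbf e_1,2)-a(x+\mathbf e_2,1)-a(x,2).
\end{split}\end{equation}

The phase shifts $\xi=(\xi_e)$ are IID real variables with a density $p$. We always assume that
\begin{equation}\label{assume}
p\text{ is even, positive and }C^2,\text{ and }(\log p)''\text{ is bounded.}
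\end{equation}
We let $f(t):=\sum_{k\in\Z}p(t+2\pi k)$ denote the density of $\xi_e$ modulo $2\pi$. Every even, positive, $C^2$ density $f$ on the circle is obtained in this way: take $p(t)=f(t)e^{-t^2/2}/\sum_k e^{-(t+2\pi k)^2/2}$. The two main examples are
\begin{itemize}
\item the \emph{XY model}, where $f(t)\propto e^{\beta\cos t}$;
\item the \emph{Villain model}, where $p$ is the centered Gaussian density of variance $\sigma$.
\end{itemize}

We also introduce a parameter $\varrho\in(0,1]$ which plays the role of a vortex fugacity. Each plaquette is \emph{open} with probability $\varrho$, independently of everything else, and vortices are allowed only on open plaquettes. The usual models correspond to $\varrho=1$. We let $\omega$ denote the pair formed by $\xi$ and the set of open plaquettes, and $\P$ its law.

Given a square $B=z+[0,\ell]^2$, let $E(B)$ be the set of edges $(x,i)$ with $x\in z+\{0,\dots,\ell-1\}^2$. It consists of the interior edges of $B$ and of the edges of its left and bottom sides. The partition function is
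\begin{equation}\label{defZ}
Z_B(\xi):=\int\sum_m\prod_{e\in E(B)}p(\xi_e+\dd\theta_e+2\pi m_e)\prod_x \dd\theta_x .
\end{equation}
Here $\theta_x$ ranges over $[0,2\pi)$ at interior vertices and $\theta=0$ on $\partial B$. The sum is over the integer forms $m$ supported on interior edges such that $\dd m=0$ on every plaquette which is not open.

When $\varrho=1$, the sum over $m$ replaces $p$ by $f$ on the interior edges. For the XY model one recovers the weight $\exp(\beta\sum_e\cos(\dd\theta_e+\xi_e))$, with the same $\beta$ as in the law of $\xi$. This is the Nishimori condition.

\subsection{The helicity modulus}

Let $\Lambda_L:=[0,L]^2$ and let $u$ be the form $u(x,i):=\ind_{\{i=1\}}$. Replacing $\xi$ by $\xi+tu$ amounts, up to the factors attached to boundary edges, to imposing the twisted boundary condition $\theta_x=tx_1$. Following \cite{FBJ}, we define the helicity modulus, in units of the temperature, as the response of the quenched free energy to this twist:
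\begin{equation}\label{defk}
\kappa_L:=-\frac1{L^2}\,\frac{\partial^2}{\partial t^2}\,\E\left[\log Z_{\Lambda_L}(\xi+tu)\right]\Big|_{t=0}.
\end{equation}

\begin{proposition}\label{exist}
The limit $\kappa:=\lim_{L\to\infty}\kappa_L$ exists, and $\kappa=\inf_L\kappa_L\ge0$. When $\varrho=1$ it depends on $p$ only through $f$.
\end{proposition}

\subsection{The pure model}

Without disorder, the existence of the transition was proved by Fr\"ohlich and Spencer \cite{FS}. Discontinuity statements were obtained by Chayes \cite{Chayes} for the stiffness and by Lammers \cite{Lam} for the dual height function. The critical line of the Coulomb gas at small fugacity was constructed by Falco \cite{Falco}, and the critical exponent $1/4$ of the XY model is the subject of the recent preprint \cite{OAI}. None of these results covers frustrated interactions.

\subsection{The bare/renormalized stiffness comparison}

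For the Villain model we have $\kappa_1=1/\sigma$, and Proposition \ref{exist} gives
\begin{equation}\label{bare}
\kappa\le 1/\sigma .
\end{equation}
The difference between the two sides comes from the polarization of bound vortex pairs. We will see in \eqref{fisher} that $\kappa_L$ is also the variance of the current $L^{-1}\partial_t\log Z_{\Lambda_L}$. The renormalized variance of the shifts, which is the variance of the current divided by the squared stiffness, is therefore $1/\kappa$. The critical value of the bare variance $\sigma$ is not expected to be universal \cite{Tang}, and the prediction of \cite{CF,NSKL,Tang,CLD} concerns $1/\kappa$. It leads to two questions.
\begin{itemize}
\item[(a)] Is $\kappa$ discontinuous at the transition, with $1/\kappa\le\pi/8$ whenever $\kappa>0$?
\item[(b)] Is the phase where $\kappa=0$ paramagnetic, with exponentially decaying correlations?
\end{itemize}

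\subsection{The main result}

We answer question (a) for every law of the shifts.

\begin{theorem}\label{gap}
For every $p$ satisfying \eqref{assume} and every $\varrho\in(0,1]$, either $\kappa=0$ or $\kappa\ge 8/\pi$.
\end{theorem}

Both alternatives occur, and the constant cannot be improved.

\begin{theorem}\label{jump}
The following holds.
\begin{itemize}
\item[(i)] For the XY model with $\varrho=1$, there exists $\beta_c\in(0,\infty)$ such that $\kappa(\beta)=0$ for $\beta<\beta_c$ and $\kappa(\beta_c)\ge8/\pi$.
\item[(ii)] For the Villain model with $\varrho\in(0,1]$, there exists $\sigma_c(\varrho)\in(0,\pi/8]$ such that
$$\kappa(\sigma,\varrho)\ge 8/\pi\ \text{ for }\sigma\le\sigma_c(\varrho),\qquad \kappa(\sigma,\varrho)=0\ \text{ for }\sigma>\sigma_c(\varrho).$$
\item[(iii)] We have $\lim_{\varrho\to0}\kappa(\sigma_c(\varrho),\varrho)=8/\pi$.
\end{itemize}
\end{theorem}

\begin{rem}
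The jump is predicted to be exactly $8/\pi$ for the XY and Villain models at fixed $\varrho$. We prove the lower bound in all cases, but the matching upper bound only in the limit $\varrho\to0$. Note also that all our statements concern the modulus \eqref{defk}, with fixed boundary angles. We do not compare it with its periodic analogue.
\end{rem}

\subsection{Decay of correlations}

The answer to question (b) is also positive. The conclusion holds at all temperatures, and not only on the Nishimori line. Given a finite set $\Omega\subset\Z^2$ and a positive continuous $2\pi$-periodic function $g$, let $\langle\cdot\rangle^{\xi}_{\Omega,g}$ denote the expectation under the probability measure on $[0,2\pi)^\Omega$ with density proportional to $\prod_{e\subset\Omega}g(\xi_e+\dd\theta_e)$.

\begin{theorem}\label{decay}
Assume that $\varrho=1$ and $\kappa=0$. There exist $c,C>0$, depending only on $p$, such that for all $\Omega$, $g$ and $x,y\in\Omega$,
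$$\left|\E\big\langle e^{i(\theta_x-\theta_y)}\big\rangle^\xi_{\Omega,g}\right|\le Ce^{-c|x-y|}.$$
\end{theorem}

Combined with Proposition \ref{exist} and Theorem \ref{gap}, this gives a finite volume criterion: correlations decay exponentially as soon as $\kappa_L<8/\pi$ for one value of $L$.

\subsection{Organization of the paper}

In Section \ref{toolbox} we identify $\kappa_L$ with a Fisher information and state two estimates, which are proved in Appendix \ref{app}.

Theorem \ref{gap} is proved in Section \ref{secgap}, by showing that half a vortex placed at random cannot be detected when $\kappa<8/\pi$. This is an analogue of the description of subcritical Gaussian multiplicative chaos by random shifts \cite{Sha}. We use a second moment computation restricted to an event which is typical on all scales. This technique is standard for logarithmically correlated fields, see e.g.\ \cite{Ber,Lac}, and our truncation follows \cite{Ber}.

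Theorem \ref{decay} is proved in Section \ref{secdecay}. Its last step is an information percolation argument in the spirit of \cite{AB,PW}.

Section \ref{seclower} contains a lower bound on $\kappa$ and the proof of Theorem \ref{jump}. The separation of charged and neutral clusters scale by scale goes back to \cite{FS}, and was pushed to the sharp constant for the pure Coulomb gas in \cite{MK}. Hierarchical decoding schemes appear in \cite{AMMSS,BH}, and we borrow the block averages from \cite{Bal}.

\section{A toolbox}\label{toolbox}

\subsection{Notation and convention}

The constant $C$ may depend on $p$ and $\varrho$ and may change from line to line. We write $C_\ell$ when it also depends on a block size $\ell$. Constants never depend on $L$. We write $\langle a,b\rangle$ and $\|a\|$ for the scalar product and the norm of forms, and $\|\cdot\|_k$ for the norm of $L^k(\P)$. A vector $h\in\R^2$ is identified with the constant form $h(x,i)=h_i$. The \emph{$\ell$-blocks} are the squares $z+[0,\ell]^2$ with $z\in\ell\Z^2$. Their edge sets $E(B)$ are disjoint. Finally we set
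$$s_e:=-(\log p)'(\xi_e).$$

\subsection{The helicity modulus as a Fisher information}\label{secfisher}

Given the open plaquettes of a square $B$, let $H_B$ be the group of forms $\eta$, supported on the interior edges of $B$, such that $\dd\eta$ takes values in $2\pi\Z$ and vanishes outside the open plaquettes. Each element of $H_B$ can be written in a unique way as $\dd\theta+2\pi m$, with $(\theta,m)$ as in \eqref{defZ}. We let $X_B$ denote the pair formed by the open plaquettes of $B$ and the class of $(\xi_e)_{e\in E(B)}$ modulo $H_B$. We call it the \emph{data} of $B$.

Formula \eqref{defZ} is an integral over $H_B$ with respect to a Haar measure. Hence $Z_B(\xi)$ is the conditional density of the class of $\xi$, given the open plaquettes. If $\xi$ is replaced by $\xi+a$, the new law of $X_B$ has therefore the following density with respect to the original one:
\begin{equation}\label{defL}
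\cL_B(a):=\frac{Z_B(\xi-a)}{Z_B(\xi)}=\E\Big[\prod_{e\in E(B)}\frac{p(\xi_e-a_e)}{p(\xi_e)}\ \Big|\ X_B\Big].
\end{equation}
Its linear part is $S_B(a):=\E[\sum_{e\in E(B)}s_ea_e\mid X_B]$.

\begin{lemma}\label{taylor}
Let $B$ be an $\ell$-block, $k\ge1$ and $A>0$. There exists $C=C(\ell,k,A)$ such that for all $a\in\R^{E(B)}$ with $\|a\|\le A$,
$$\|S_B(a)\|_k\le C\|a\|\quad\text{and}\quad\|\cL_B(a)-1-S_B(a)\|_k\le C\|a\|^2 .$$
\end{lemma}

Since $\E[\cL_B(tu)]=1$ for all $t$, differentiating twice in \eqref{defk} gives the usual identity $\ell^2\kappa_\ell=\E[S_B(u)^2]$. More generally, for $h,h'\in\R^2$,
\begin{equation}\label{fisher}
\E[S_B(h)S_B(h')]=\ell^2\kappa_\ell\;h\cdot h' .
\end{equation}
Indeed $X_B$ splits into two independent parts. The first one consists of the values of $\xi$ on the left and bottom sides, and contributes $\ell\,\E[s_e^2]\,h\cdot h'$. The second one involves only the interior edges. As $p$ is even, its contribution is invariant under the symmetries of the square, and is thus also a multiple of $h\cdot h'$.

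\begin{proof}[Proof of Proposition \ref{exist}]
Tile $\Lambda_L$ with $\lfloor L/\ell\rfloor^2$ blocks of side $\ell$ and at most $2\ell L$ blocks of side one. We have $H_B\subset H_{\Lambda_L}$ for each tile, so that $X_{\Lambda_L}$ is a function of the independent variables $X_B$. Conditional expectation contracts the $L^2$ norm, hence
$$L^2\kappa_L\le L^2\kappa_\ell+2\ell L\kappa_1 .$$
This gives $\limsup_L\kappa_L\le\inf_\ell\kappa_\ell$. If $\varrho=1$, the interior part of the data is a function of $\xi$ modulo $2\pi$, and the boundary part contributes only $\kappa_1/L$ to $\kappa_L$.
\end{proof}

\subsection{Vortex fields and their cost}

Let $\ell\ge2$ and let $L$ be a multiple of $\ell$. For an $\ell$-block $B$ and a plaquette $x$, let $r_B(x)$ be one plus the Euclidean distance from $B$ to the center of $x$.

\begin{lemma}\label{vortex}
Consider one or two plaquettes $x_i$ of $\Lambda_L$, called cores, at distance at least $L/4$ from $\partial\Lambda_L$, and charges $n_i\in\{-1,0,1\}$. Let $t_1,\dots,t_4\in[-\pi,\pi]$ satisfy $\sum_jt_j=2\pi\sum_in_i$. There exists a form $a$ on the edges of $\Lambda_L$ with the following properties.
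\begin{itemize}
\item[(i)] We have $\dd a=2\pi\sum_in_i\delta_{x_i}$, and $a=t_j/L$ on each edge of the $j$-th side of $\Lambda_L$, oriented counterclockwise.
\item[(ii)] For each $\ell$-block $B\subset\Lambda_L$ there exists $h_B\in\R^2$ such that, with $r_B:=\min_ir_B(x_i)$,
\begin{equation}\label{hB}
|h_B|\le\sum_i\frac{1}{r_B(x_i)}+\frac CL,\qquad \big\|a|_{E(B)}-h_B\big\|\le\frac{C_\ell}{r_B^2}.
\end{equation}
\end{itemize}
\end{lemma}

Given such a form and $\lambda\in[-1,1]$, we modify $\omega$ by adding $\lambda a$ to $\xi$ and by declaring the cores open. The data of the $\ell$-blocks remain independent. We let $\cL_B$ denote the density of the new law of $X_B$. It equals $\cL_B(\lambda a)$, multiplied by $\varrho^{-1}\ind_{\{x_i\text{ open}\}}$ for each core $x_i$ in $B$. Since $r_B=1$ when $B$ contains a core, Lemmas \ref{taylor} and \ref{vortex} give
\begin{equation}\label{expand}
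\|\cL_B-1-\lambda S_B(h_B)\|_3\le C_\ell\,r_B^{-2}.
\end{equation}
Using \eqref{fisher} we obtain
\begin{equation}\label{norms}
\|\cL_B-1\|_2\le|\lambda|\,\ell\sqrt{\kappa_\ell}\,|h_B|+C_\ell\,r_B^{-2},\qquad\|\cL_B-1\|_3\le C_\ell\,r_B^{-1}.
\end{equation}
Finally, for two such densities, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\E[\cL_B\cL'_B]\le\exp\big(\|\cL_B-1\|_2\,\|\cL'_B-1\|_2\big).
\end{equation}

\section{The gap in the values of the helicity modulus}\label{secgap}

Let us first describe the argument. We add to the disorder a flux $\pi$ through one plaquette and a flux $-\pi$ through another one. We can also do the same with the signs reversed. Since $\pi=-\pi$ modulo $2\pi$, both operations produce the same data in the large box. On the other hand they induce opposite macroscopic currents, of size proportional to $\kappa$. Under $\P$ the macroscopic current is almost a function of the data of the large box, because $\kappa_\ell$ converges. If the modified laws are not singular with respect to $\P$, these facts are compatible only when $\kappa=0$.

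\subsection{Change of measure}

Let $\mathsf m=(x,y)$ be a pair of plaquettes whose centers lie within distance $L/100$, in each coordinate, of $(L/2,L/3)$ and $(L/2,2L/3)$ respectively. Let $a_{\mathsf m}$ be the form given by Lemma \ref{vortex} with charges $+1$ at $x$ and $-1$ at $y$, and with $t_j=0$. Its construction in Appendix \ref{app} does not depend on $\ell$.

Let $\Q^\pm_{\mathsf m}$ be the law obtained from $\P$ by adding $\pm a_{\mathsf m}/2$ to $\xi$ and declaring $x$ and $y$ open. Let $\Q^\pm$ be the uniform average of $\Q^\pm_{\mathsf m}$ over $\mathsf m$. For $\ell$ dividing $L$, let $\cF_\ell$ be the $\sigma$-field generated by the data of the $\ell$-blocks of $\Lambda_L$. It decreases when $\ell$ is replaced by a multiple. When $x$ and $y$ are open we have $a_{\mathsf m}\in H_{\Lambda_L}$, and hence
\begin{equation}\label{same}
\Q^+=\Q^-\quad\text{on }\cF_L .
\end{equation}
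We define the current at scale $\ell$ by
$$J_\ell:=\frac1L\,\E\Big[\sum_{e\in E(\Lambda_L)}s_eu_e\ \Big|\ \cF_\ell\Big]=\frac1L\sum_BS_B(u),$$
where the last sum is over the $\ell$-blocks of $\Lambda_L$. By \eqref{fisher} we have $\E[J_\ell^2]=\kappa_\ell$. Since $J_L=\E[J_\ell\mid\cF_L]$, it follows that
\begin{equation}\label{pyth}
\E[(J_\ell-J_L)^2]=\kappa_\ell-\kappa_L .
\end{equation}
The next two results control the cost of the change of measure and its effect on the current.

\begin{proposition}\label{contig}
Assume that $\ell\ge2$ and $\kappa_\ell<8/\pi$. For every $\eps>0$ there exists $\delta>0$ such that, for all large multiples $L$ of $\ell$ and all $A\in\cF_\ell$,
$$\P(A)\le\delta\quad\Rightarrow\quad\Q^\pm(A)\le\eps .$$
\end{proposition}

\begin{proposition}\label{current}
There exists $C_*$ such that, for every $\ell\ge2$ and all large enough multiples $L$ of $\ell$,
$$\Q^\pm[J_\ell^2]\le C_*\quad\text{and}\quad\big|\Q^+[J_\ell]-\Q^-[J_\ell]\big|\ge\kappa .$$
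\end{proposition}

\begin{proof}[Proof of Theorem \ref{gap}]
Assume that $\kappa<8/\pi$, and fix $\ell_0\ge2$ with $\kappa_{\ell_0}<8/\pi$. Let $\ell$ be a multiple of $\ell_0$ and $L$ a large multiple of $\ell$. Given $K>0$, let $\varphi$ be the projection of $\R$ onto $[-K,K]$. By \eqref{same} we have $\Q^+[\varphi(J_L)]=\Q^-[\varphi(J_L)]$. Since $|t-\varphi(t)|\le t^2/K$, Proposition \ref{current} yields
\begin{equation}
\kappa\le\frac{2C_*}K+\sum_\pm\Q^\pm\big[\min(|J_\ell-J_L|,2K)\big].
\end{equation}
We let $L\to\infty$ and then $\ell\to\infty$. By \eqref{pyth}, $J_\ell-J_L$ tends to zero in $\P$-probability. This variable is $\cF_{\ell_0}$-measurable, so Proposition \ref{contig}, applied with $\ell_0$, shows that it also tends to zero in $\Q^\pm$-probability. Hence $\kappa\le2C_*/K$ for every $K$, and $\kappa=0$.
\end{proof}

\subsection{Proof of Proposition \ref{contig}}

We fix the sign and drop it from the notation. The density of $\Q_{\mathsf m}$ on $\cF_\ell$ is $\cL_{\mathsf m}:=\prod_B\cL_B$, with $|\lambda|=1/2$ in \eqref{expand}. Since $\kappa_\ell<8/\pi$, we can choose $\alpha\in(0,1)$ and $\gamma$ such that
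\begin{equation}\label{gamma}
(1+\alpha)\frac{\pi\kappa_\ell}4<\gamma<2 .
\end{equation}
For $k\ge0$ set $\rho_k:=2^{-k}L/10$. For $z\in\{x,y\}$, let $\cL^{z,k}$ be the product of the $\cL_B$ over the blocks with $\rho_k<r_B(z)\le\rho_0$. Given $K\ge1$, we define
$$\cG_{\mathsf m}:=\big\{\forall z\in\{x,y\},\ \forall k\ge0,\quad\cL^{z,k}\le K2^{\gamma k}\big\}.$$

We first show that $\cG_{\mathsf m}$ is typical under $\Q_{\mathsf m}$. For $t\ge-1$ we have
$$(1+t)^{1+\alpha}\le1+(1+\alpha)t+\tfrac12\alpha(1+\alpha)t^2+|t|^3 .$$
For the blocks which appear in $\cL^{z,k}$ we have $r_B=r_B(z)$ and $|h_B|\le r_B^{-1}+C/L$. Hence \eqref{norms} gives
$$\log\E\big[\cL_B^{1+\alpha}\big]\le\frac{\alpha(1+\alpha)}2\,\frac{\kappa_\ell}4\,\frac{\ell^2}{r_B^2}+C_\ell\Big(\frac1{r_B^3}+\frac1{Lr_B}\Big).$$
By comparison with an integral, the sum of $\ell^2/r_B^2$ over these blocks is at most $2\pi k\log2+C_\ell$. The sum of the error terms is bounded. Thus
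$$\E\big[(\cL^{z,k})^{1+\alpha}\big]\le C_\ell\,2^{\,\alpha(1+\alpha)\pi\kappa_\ell k/4}.$$
The left-hand side equals $\Q_{\mathsf m}[(\cL^{z,k})^\alpha]$. By Markov's inequality and the first inequality in \eqref{gamma}, we can sum over $k$ and obtain
\begin{equation}\label{typical}
\Q_{\mathsf m}(\cG_{\mathsf m}^\complement)\le C_\ell K^{-\alpha}.
\end{equation}

We now bound the restricted second moment. Let $\mathsf m'=(x',y')$ be another pair, and use primes for the quantities attached to it. Set $\delta_x:=1+|x-x'|$ and $\delta_y:=1+|y-y'|$. For $z\in\{x,y\}$ choose $k_z$ such that $\rho_{k_z}\in(\delta_z/4,\delta_z/2]$. On $\cG_{\mathsf m}$ we have
$$\cL_{\mathsf m}\le K^2\Big(\frac L{\delta_x}\Big)^\gamma\Big(\frac L{\delta_y}\Big)^\gamma\prod_{B\in\mathcal R}\cL_B,$$
where $\mathcal R$ is the set of blocks which appear neither in $\cL^{x,k_x}$ nor in $\cL^{y,k_y}$. By independence, \eqref{norms} and \eqref{CS},
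\begin{equation}\label{rest}
\E\Big[\cL_{\mathsf m'}\prod_{B\in\mathcal R}\cL_B\Big]\le\exp\Big(C_\ell\sum_{B\in\mathcal R}\frac1{r_Br'_B}\Big).
\end{equation}
The blocks of $\mathcal R$ are of two kinds.
\begin{itemize}
\item Those with $r_B>L/10$ also have $r_B'\ge L/20$, and there are at most $L^2$ of them.
\item Those with $r_B(z)\le\delta_z/2$ for some $z\in\{x,y\}$ have $r'_B\ge\delta_z/C_\ell$, and the sum of $1/r_B$ over them is at most $C_\ell\delta_z$.
\end{itemize}
Hence the right-hand side of \eqref{rest} is bounded by $C_\ell$.

Let $\Psi$ be the average over $\mathsf m$ of $\cL_{\mathsf m}\ind_{\cG_{\mathsf m}}$. Since $\gamma<2$, the average of $(L/\delta_x)^\gamma(L/\delta_y)^\gamma$ over $(\mathsf m,\mathsf m')$ is bounded, and therefore $\E[\Psi^2]\le C_\ell K^2$. Together with \eqref{typical}, this gives for $A\in\cF_\ell$
$$\Q(A)\le C_\ell K^{-\alpha}+\E[\Psi\ind_A]\le C_\ell K^{-\alpha}+C_\ell K\sqrt{\P(A)} .$$
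We conclude by choosing first $K$ and then $\delta$. \qed

\subsection{Proof of Proposition \ref{current}}

By \eqref{expand}, \eqref{fisher} and \eqref{hB},
$$\Q^\pm_{\mathsf m}[S_B(u)]=\E[S_B(u)\cL_B]=\pm\frac{\kappa_\ell}2\sum_{e\in E(B)}a_{\mathsf m}(e)u_e+O\big(C_\ell r_B^{-2}\big).$$
Let $R(k)$ be the sum of $a_{\mathsf m}$ over the horizontal edges at height $k$. Since $a_{\mathsf m}$ vanishes on $\partial\Lambda_L$, we have $R(0)=0$, and $R(k)-R(k+1)$ is the sum of $\dd a_{\mathsf m}$ over the $k$-th row of plaquettes. Hence $\langle a_{\mathsf m},u\rangle=-2\pi(y_2-x_2)$, and
\begin{equation}\label{mean}
\Q^\pm_{\mathsf m}[J_\ell]=\mp\pi\kappa_\ell\,\frac{y_2-x_2}L+O\Big(C_\ell\frac{\log L}L\Big).
\end{equation}
As $y_2-x_2\ge3L/10$ and $\kappa_\ell\ge\kappa$, this proves the second assertion.

The blocks are independent under $\Q^\pm_{\mathsf m}$. By H\"older's inequality and \eqref{norms}, the variance of $J_\ell$ under this law is at most
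$$\frac1{L^2}\sum_B\E[S_B(u)^2\cL_B]\le\kappa_\ell+\frac{C_\ell}{L^2}\sum_B\frac1{r_B}\le\kappa_\ell+\frac{C_\ell}L .$$
Since $\kappa_\ell\le\kappa_1$, the first assertion follows from this bound and \eqref{mean}. \qed

\section{Exponential decay of correlations}\label{secdecay}

In this section $\varrho=1$ and $\kappa=0$. We rotate the spins at the vertices of a coarse grid by independent angles in $\{0,\pi\}$. This forces a vortex in some of the cells, and we place it at random. We first check that the result is almost invisible in each cell, and then conclude by percolation.

\subsection{The contribution of one cell}

Let $t=(t_1,\dots,t_4)\in\{-\pi,0,\pi\}^4$ satisfy $\sum_jt_j=2\pi n$ with $n\in\{-1,0,1\}$. Choose a plaquette $x$ uniformly among those at distance at least $L/4$ from $\partial\Lambda_L$. Add to $\xi$ the form given by Lemma \ref{vortex} for $t$, with the single core $x$ and charge $n$. Let $\Q_t$ be the resulting law of the data of the $\ell$-blocks of $\Lambda_L$.

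\begin{lemma}\label{cell}
There exist $\ell$, a multiple $L$ of $\ell$, and probability measures $\nu$ and $\nu_t$ such that for all $t$ as above,
$$\Q_t=\tfrac{15}{16}\,\nu+\tfrac1{16}\,\nu_t .$$
\end{lemma}

\begin{proof}
There are finitely many values of $t$. It is therefore enough to show that each $\Q_t$ can be made arbitrarily close to $\P$ in total variation, since the minimum of their densities then has integral close to one.

Let $x,x'$ be two positions of the core, and $\delta:=1+|x-x'|$. By \eqref{hB} and \eqref{norms} we have $\|\cL_B-1\|_2\le C\ell\sqrt{\kappa_\ell}/r_B+C_\ell/r_B^2$. Comparison with integrals gives
$$\sum_B\frac{\ell^2}{r_Br'_B}\le C\log\frac{4L}\delta+\frac{C_\ell}{\delta},\qquad\sum_B\Big(\frac1{r_B^2r'_B}+\frac1{r_B(r'_B)^2}\Big)\le\frac{C_\ell}{\sqrt\delta},$$
where $C$ does not depend on $\ell$. By \eqref{CS},
$$\E\Big[\prod_B\cL_B\cL'_B\Big]\le\Big(\frac{4L}\delta\Big)^{C\kappa_\ell}e^{C_\ell/\sqrt\delta}.$$
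We take $\ell$ so large that $C\kappa_\ell\le1$ and average over $x$ and $x'$. With $z,z'$ independent and uniform in $[1/4,3/4]^2$, we get
$$\limsup_{L\to\infty}\E\Big[\Big(\frac{\dd\Q_t}{\dd\P}\Big)^2\Big]\le E\Big[\Big(\frac4{|z-z'|}\Big)^{C\kappa_\ell}\Big].$$
The right-hand side tends to one when $\ell\to\infty$, because $\kappa=0$.
\end{proof}

\subsection{Proof of Theorem \ref{decay}}

Fix $\ell$ and $L$ as in Lemma \ref{cell}. We may assume that $x=0$. Set $N:=\lfloor|y|_\infty/L\rfloor$, which we may assume to be positive, and let
$$\Lambda:=[-NL,NL]^2,\qquad\Phi(\xi):=\langle e^{i(\theta_0-\theta_y)}\rangle^\xi_{\Omega,g}.$$
If $a=\dd\psi+2\pi m\in H_\Lambda$, where $\psi$ vanishes outside the interior of $\Lambda$, a change of variables gives
\begin{equation}\label{covar}
\Phi(\xi+a)=e^{-i\psi(0)}\Phi(\xi).
\end{equation}
The origin is interior to no $\ell$-block. Hence \eqref{covar} shows that $\Phi$ is a function of the data of the $\ell$-blocks of $\Lambda$ and of $(\xi_e)_{e\notin E(\Lambda)}$.

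We call the $L$-blocks of $\Lambda$ \emph{cells}. Independently of $\xi$, attach IID uniform bits $b_v\in\{0,1\}$ to the vertices of $L\Z^2$ which are interior to $\Lambda$, and set $b_v=0$ on $\partial\Lambda$. To each side of a cell, oriented upwards or to the right, assign the increment $\pi$ if the bits at its ends differ, and $0$ otherwise. The counterclockwise sum of the increments around a cell lies in $\{-2\pi,0,2\pi\}$. In each cell, independently, we choose a random form with these increments as in the definition of $\Q_t$. These forms agree on common sides. Together they define a form $a\in H_\Lambda$, independent of $\xi$, for which $\psi(0)=\pi b_0$ modulo $2\pi$. Therefore
\begin{equation}\label{bit}
\E[\Phi(\xi)]=E\big[(-1)^{b_0}\Phi(\xi+a)\big].
\end{equation}

Given the bits, the data of $\xi+a$ in the different cells are independent, with laws $\Q_t$. By Lemma \ref{cell} we can sample them as follows. Each cell is \emph{active} with probability $1/16$, independently of the other cells and of the bits. We use $\nu_t$ in active cells and $\nu$ in the others.

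Let $\mathcal K$ consist of the origin and of the corners of all active cells which are connected to it by a chain of active cells sharing corners. Each active cell has either all or none of its corners in $\mathcal K$. Condition on the active cells, and suppose that $\mathcal K$ does not meet $\partial\Lambda$. Flipping the bits in $\mathcal K$ then preserves the law of the bits and the conditional law of the data, and it changes $b_0$. Such configurations contribute zero to \eqref{bit}. If $\mathcal K$ meets $\partial\Lambda$, there is a chain of $N$ distinct active cells starting at the origin. Hence
$$|\E[\Phi(\xi)]|\le4\cdot8^{N-1}\cdot16^{-N}\le2^{-N},$$
which ends the proof. \qed

\section{The lower bound on the helicity modulus}\label{seclower}

\subsection{Proof of Theorem \ref{jump}}

The remaining ingredient is the following estimate, which complements \eqref{bare}.

\begin{proposition}\label{lower}
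For every $\sigma_0<\pi/8$ there exists $C(\sigma_0)$ such that, for the Villain model with $\sigma\le\sigma_0$ and $\varrho\in(0,1]$,
$$\kappa\ge\frac1\sigma-C(\sigma_0)\frac{\zeta}{\sigma^2},\qquad\text{where }\ \zeta:=\varrho\,e^{-\pi^2/(8\sigma)} .$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{jump}]
Each $\kappa_L$ is continuous in $\sigma$, respectively in $\beta$, so that $\kappa=\inf_L\kappa_L$ is upper semicontinuous. By Theorem \ref{gap}, the set $\{\kappa>0\}=\{\kappa\ge8/\pi\}$ is closed in $(0,\infty)$.

Adding independent noise to $\xi$ acts on the data by a Markov kernel which commutes with shifts. It can thus only decrease the Fisher information. For the Villain model this shows that $\kappa$ is nonincreasing in $\sigma$. It is positive for small $\sigma$ by Proposition \ref{lower}, and it vanishes for $\sigma>\pi/8$ by \eqref{bare} and Theorem \ref{gap}. This proves (ii).

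For $\sigma_0<\pi/8$ and $\varrho$ small, Proposition \ref{lower} gives $\kappa(\sigma_0,\varrho)>0$, so that $\sigma_c(\varrho)\ge\sigma_0$. Then $8/\pi\le\kappa(\sigma_c(\varrho),\varrho)\le1/\sigma_0$, which proves (iii).

For the XY model, $\kappa$ is at most the Fisher information of $f$, which is $\beta\,\E[\cos\xi_e]\le\beta$. Thus $\kappa=0$ for $\beta<8/\pi$. It remains to show that $\kappa>0$ for some $\beta$, since we can then take $\beta_c:=\min\{\beta:\kappa(\beta)>0\}$.

Fix $\sigma\le\sigma_c(1)$. The Fourier coefficients of $f$ are the ratios of modified Bessel functions $\hat f(n)=I_{|n|}(\beta)/I_0(\beta)$. From $I_{n-1}=I_{n+1}+(2n/\beta)I_n$ and $I_{n+1}\le I_n$ we get
$$e^{-|n|(|n|+1)/\beta}\le\hat f(n)\le1.$$
When $\beta\to\infty$, the Fourier series with coefficients $e^{-\sigma n^2/2}/\hat f(n)$ therefore converges uniformly to the wrapped Gaussian density, which is positive. For large $\beta$ this series is a probability density $\mu$, and $f*\mu$ is the wrapped Gaussian density. Hence $\kappa(\beta)\ge\kappa(\sigma,1)>0$.
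\end{proof}

\subsection{Decomposing the proof of Proposition \ref{lower}}

From now on $p$ is Gaussian and $\sigma\le\sigma_0$. We write $|\cdot|$ for the supremum norm on $\Z^2$. We use a large integer $M$, depending only on $\sigma_0$. The constants $C$ are now absolute, and the constants $C_M$ depend only on $M$ and $\sigma_0$.

The \emph{observation} $O_x$ at a plaquette $x$ records whether $x$ is open. It also records $\dd\xi(x)$ modulo $2\pi$ if $x$ is open, and $\dd\xi(x)$ itself otherwise. For every $\ell$, the observations are functions of the data of the $\ell$-blocks of $\Z^2$. Our aim is to show that they nearly determine the large scale averages of $\dd\xi$.

For $v\in\Z^2$ set $[v]:=Mv+\{0,\dots,M-1\}^2$. For a form $A$ and a function $F$ on the plaquettes, we define
\begin{equation}\begin{split}
\cA A(v,i)&:=\frac1{M^2}\sum_{x\in[v]}\sum_{k=0}^{M-1}A(x+k\mathbf e_i,i),\\
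\cA F(v)&:=\frac1{M^2}\sum_{x\in[v]}\sum_{x'\in[0]}F(x+x')=:\sum_x\phi_v(x)F(x).
\end{split}\end{equation}
By Stokes' formula, $\dd\cA=\cA\dd$. On forms, the matrix of $\cA$ has row sums $M$ and column sums $1/M$, so that $\cA$ is a contraction of $\ell^2$. The weights satisfy
$$\phi_v\ge 0,\qquad\sum_v\phi_v(x)=1,\qquad\sum_x\phi_v(x)=M^2,\qquad|\phi_v(x)-\phi_v(x')|\le2|x-x'|/M,$$
and $\phi_v$ is supported in $Mv+[0,2M)^2$.

A random field is \emph{$j$-local} if its value at the plaquette $v$, or at the edges $(v,i)$, depends only on $\omega$ within distance $20M^j$ of $M^jv$. Values of $j$-local fields on two sets at distance larger than $40$ are independent. We say that $\omega$ and $\omega'$ \emph{agree at $(j,v)$} if they give the same observations within distance $20M^j$ of $M^jv$. Primes denote quantities evaluated at $\omega'$. Statements about pairs $(\omega,\omega')$ are meant for all pairs in a set of full $\P$-measure, which may shrink at each step of the induction below.

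\begin{proposition}\label{RG}
There exist $M$ and $\zeta_0>0$, depending only on $\sigma_0$, such that for $\zeta\le\zeta_0$ one can construct $j$-local forms $A_j$ and $j$-local fields $U_j\ge0$, for $j\ge0$, with the following properties. Here $b_j:=2^{1-j}\zeta$.
\begin{itemize}
\item[(a)] We have $A_0=\xi$ and $A_{j+1}=\cA A_j+c_{j+1}$, where $c_{j+1}$ is centered and $(j+1)$-local, and $\E[c_{j+1}(e)^2]\le C_Mb_j$.
\item[(b)] If $\omega$ and $\omega'$ agree at $(j,v)$, then $q:=(\dd A_j(v)-\dd A'_j(v))/2\pi$ is an integer, and $q^6\le U_j(v)U'_j(v)$.
\item[(c)] We have $\E[U_j(v)]\le b_j$.
\end{itemize}
\end{proposition}

Property (b) says that two configurations with the same observations can differ by a vortex at scale $M^j$ only if one of them makes $U_j$ large.

The fields $c_i$ are centered and have a bounded range of dependence, and $\cA$ is a contraction. Hence (a) implies that for every finitely supported form $h$,
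\begin{equation}\label{near}
\big\|\langle A_j-\cA^j\xi,h\rangle\big\|_2\le\sum_{i=1}^j\big\|\langle c_i,(\cA^*)^{j-i}h\rangle\big\|_2\le C_M\sqrt\zeta\,\|h\| .
\end{equation}

\begin{proof}[Proof of Proposition \ref{lower}]
We may assume that $\zeta\le\zeta_0$, since otherwise the bound is trivial for $C(\sigma_0)\ge\sigma_0/\zeta_0$. Let $\cO$ be the $\sigma$-field of all observations. Apply (b) to two copies of $\omega$ which are conditionally independent given $\cO$. As $q^2\le|q|^3\le(U_jU_j')^{1/2}$, we get
$$\E[\Var(\dd A_j(0)\mid\cO)]=2\pi^2E[q^2]\le2\pi^2b_j.$$

Define the form $h_j$ by $\langle\xi,h_j\rangle=\cA^j\dd\xi(0)$. It is the rotated gradient of the weight $\phi_0$ with $M$ replaced by $M^j$. This weight is a product of two tent functions of height one and half-width $M^j$. Consequently $\|h_j\|^2\to8/3$ when $j\to\infty$. Moreover, for fixed $\ell$, the form $h_j$ is within $o(1)$ in norm of a form which is constant on each $\ell$-block. By \eqref{near},
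$$\E\big[\Var(\langle\xi,h_j\rangle\mid\cO)\big]\le C_M\zeta\|h_j\|^2+o(1).$$
Since $s=\xi/\sigma$, we obtain with \eqref{fisher}
$$\frac{\sigma-C_M\zeta}{\sigma^2}\|h_j\|^2-o(1)\le\E\big[\E[\langle s,h_j\rangle\mid\cO]^2\big]\le\sum_B\E[S_B(h_j)^2]=\kappa_\ell\|h_j\|^2+o(1).$$
It remains to let $j\to\infty$ and then $\ell\to\infty$.
\end{proof}

We prove Proposition \ref{RG} by induction. For $j=0$, set $\lambda:=\pi/(4\sigma)>2$ and
$$U_0(x):=\ind_{\{x\text{ open}\}}\,e^{\lambda(|\dd\xi(x)|-\pi)} .$$
If $q\ne0$ then $x$ is open and $U_0(x)U_0'(x)\ge e^{2\pi\lambda(|q|-1)}\ge q^6$. As $\dd\xi(x)$ has variance $4\sigma$, we have $\E[U_0(x)]\le2\varrho e^{2\sigma\lambda^2-\pi\lambda}=b_0$.

In the next three subsections we assume that $A:=A_j$ and $U:=U_j$ have been constructed, so that \eqref{near} holds at level $j$. The parameters are chosen in the following order: a small absolute constant $\eps$, a large absolute constant $K$, then $M$, and finally $\zeta_0$.

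\subsection{The cost of an ambiguity}

For $w\in\Z^2$ we introduce the windows
$$W_w:=\{x:|x-Mw|\le4M\},\qquad W^+_w:=\{x:|x-Mw|\le5M\}.$$
Let $\cO_w$ be the collection of observations within distance $6M^{j+1}$ of $M^{j+1}w$. An integer function $D$ on $W_w^+$ is called \emph{harmless} if it vanishes on $W_w$, or if
\begin{equation}\label{harmless}
\operatorname{diam}(\supp D)\le80,\qquad\sum_xD(x)=0,\qquad\max|D|\le\eps M .
\end{equation}

To detect a net charge we use a logarithmic test function. Let $\chi(x)$ be equal to $1$ when the Euclidean norm of $x$ is at most $200$, equal to $0$ when it is at least $M/2$, and affine in the logarithm of this norm in between. Set
$$\tau:=\sigma_0\|\dd\chi\|^2=\frac{2\pi\sigma_0+o(1)}{\log M},\qquad Y(x):=\sum_{x'}\chi(x'-x)\,\dd A(x').$$
Let $T(x)$ be the projection onto $[M^{-3},M^3]$ of $2e^{-\pi^2/\tau}\cosh(\pi Y(x)/\tau)$. This projection is monotone and commutes with $t\mapsto1/t$, so that
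\begin{equation}\label{TT}
|Y(x)-Y'(x)|\ge2\pi\quad\Rightarrow\quad T(x)T'(x)\ge1 .
\end{equation}

After summation by parts, $Y(x)=\langle A,h\rangle$ for a form $h$ with $\|h\|=\|\dd\chi\|$, supported at distance larger than $40$ from $x$. In particular $T(x)$ is independent of $U(x)$. By \eqref{near}, $Y(x)$ is within $C_M\sqrt\zeta$ in $L^2$ of a centered Gaussian variable of variance at most $\tau$. Since $T$ is a $C_M$-Lipschitz function of $Y$,
\begin{equation}\label{ET}
\E[T(x)]\le M^{-3}+2e^{-\pi^2/(2\tau)}+C_M\sqrt\zeta .
\end{equation}
The middle term is $M^{-\pi/(4\sigma_0)+o(1)}$, which is $o(M^{-2})$. This is where the assumption $\sigma_0<\pi/8$ is essential.

With all sums ranging over $W_w^+$, we define
\begin{equation}\label{defV}
V_w:=K\Big(M^{-3}\sum_xU(x)+\sum_xU(x)T(x)+M^6\sum_{|x-x'|>40}U(x)U(x')\Big).
\end{equation}
By independence,
$$\E[V_w]\le CKb_j\big(M^{-1}+M^2\sup_x\E[T(x)]+M^{10}b_j\big).$$
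In view of \eqref{ET}, we can choose $M$ large and then $\zeta_0$ small, independently of $j$, so that
\begin{equation}\label{EV}
\E[V_w]\le10^{-6}\,b_j .
\end{equation}

\begin{lemma}\label{cost}
Assume that $\omega$ and $\omega'$ give the same $\cO_w$. Then $D:=(\dd A-\dd A')/2\pi$ is integer valued on $W_w^+$. If $K$ is large enough, its restriction to $W_w^+$ satisfies the following.
\begin{itemize}
\item[(i)] If $D\not\equiv0$, then $V_wV_w'\ge M^{-6}$.
\item[(ii)] If $D$ is not harmless, then $V_wV'_w\ge1$.
\item[(iii)] We have $|\cA D(w)|^6\le V_wV'_w$.
\end{itemize}
\end{lemma}

\begin{proof}
The two configurations agree at $(j,x)$ for all $x\in W_w^+$, so that (b) applies. Assume that $\mu:=\max|D|\ge1$, and let $x_0$ attain the maximum. Then $U(x_0)U'(x_0)\ge\mu^6$, and the first sum in \eqref{defV} gives
\begin{equation}\label{first}
V_wV_w'\ge K^2(\mu/M)^6 .
\end{equation}
This proves (i). If $D$ vanishes on $W_w$, then it is harmless and $\cA D(w)=0$. Otherwise there are three cases.

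Suppose that $\supp D$ has diameter larger than $80$. It then contains a point $x_1$ with $|x_1-x_0|>40$, and the third sum gives $V_wV_w'\ge K^2M^{12}\mu^6$. On the other hand $|\cA D(w)|\le M^2\mu$.

Suppose that the diameter is at most $80$ and that $\sum D\ne0$. Then $\chi(\cdot-x_0)$ is supported in $W_w^+$ and equals one on $\supp D$, so that $|Y(x_0)-Y'(x_0)|\ge2\pi$. By \eqref{TT}, the second sum gives $V_wV_w'\ge K^2\mu^6$. On the other hand $|\cA D(w)|\le81^2\mu$.

Suppose finally that the diameter is at most $80$ and that $\sum D=0$. The regularity of $\phi_w$ gives $|\cA D(w)|\le C\mu/M$, and $D$ is harmless unless $\mu>\eps M$. We conclude with \eqref{first}.
\end{proof}

\subsection{Removing the neutral clusters}

We first guess $\dd A$ in each window. Given $\cO_w$, the restriction of $\dd A$ to $W_w^+$ takes countably many values. The event $\{V_w\le\E[V_w\mid\cO_w]\}$ has positive conditional probability. Using a fixed enumeration, we select one of the values taken with positive conditional probability on this event, and call it $F_w$.

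Thus $F_w$ is a function of $\cO_w$. It is the value of $\dd A$ for some configuration $\omega^*$ which gives the same $\cO_w$ and satisfies $V_w(\omega^*)\le\E[V_w\mid\cO_w]$. Set
$$D_w:=\frac{\dd A-F_w}{2\pi}\ \text{ on }W_w^+,\qquad\bar V_w:=V_w+\E[V_w\mid\cO_w].$$
For every $\omega'$ which gives the same $\cO_w$ as $\omega$, we have $\bar V_w\bar V'_w\ge V_w(\omega)V_w(\omega^*)$. Hence, by Lemma \ref{cost},
\begin{equation}\label{bad}
D_w\not\equiv0\ \Rightarrow\ \bar V_w\ge M^{-3},\qquad\quad D_w\text{ not harmless}\ \Rightarrow\ \bar V_w\bar V'_w\ge1 .
\end{equation}

We now patch these guesses together without cutting through small clusters. Let $r_1:=441\cdot80$ and $r_2:=441(80+r_1)$, and assume that $M\ge100r_2$. The \emph{clusters} of a set $\Delta\subset\Z^2$ are its connected components when points at distance at most $r_1$ are joined. If $x$ belongs to a cluster of $\Delta$ of diameter at most $r_2$, let $w_\Delta(x)$ be the index $w$ such that $[w]$ contains the lexicographically smallest point of this cluster. For every other $x$, let $w_\Delta(x)$ be the index $w$ such that $x\in[w]$.

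We apply this rule first to the set where the guesses conflict,
$$\Delta:=\{x:\ F_w(x)\ne F_{w'}(x)\text{ for some }w,w'\text{ with }x\in W_w\cap W_{w'}\},$$
and we set
$$F(x):=F_{w_\Delta(x)}(x),\qquad n:=(\dd A-F)/2\pi .$$
We apply it a second time to the support of the integer field $n$. Let $P_v:=\{x:w_{\supp n}(x)=v\}$ and $N(v):=\sum_{x\in P_v}n(x)$. The function
\begin{equation}\label{dip}
v'\mapsto\sum_{x\in P_v}n(x)\big(\phi_{v'}(x)-\ind_{\{v'=v\}}\big)
\end{equation}
has zero sum and is supported on the plaquettes $v'$ with $|v'-v|\le2$. By means of a fixed linear map, we write it as $\dd\gamma_v$ for a form $\gamma_v$ supported on the interior edges of this $5\times5$ square. Summing over $v$ gives $\cA n-N=\dd\sum_v\gamma_v$.

Let $\tilde c$ be the form $-2\pi\sum_v\gamma_v$, reduced modulo $2\pi$ on each edge so that it takes values in $[-\pi,\pi)$. We define
$$c_{j+1}:=\tilde c-\E[\tilde c],\qquad A_{j+1}:=\cA A+c_{j+1},\qquad G:=\cA F-\dd\E[\tilde c].$$
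Then
\begin{equation}\label{integer}
\dd A_{j+1}(v)-G(v)=2\pi\cA n(v)+\dd\tilde c(v)\in2\pi\Z .
\end{equation}
This quantity equals $2\pi N(v)$ if the reduction has no effect on the four edges of $v$.

Let us check locality. The values of $\tilde c$ on these four edges, and the value $G(v)$, involve only $\dd A$ within distance $5M$ of $Mv$ and the guesses $F_w$ with $|w-v|\le10$. Hence $c_{j+1}$ and $A_{j+1}$ are $(j+1)$-local. Moreover $G(v)$ depends only on these guesses, so that $G(v)=G'(v)$ when $\omega$ and $\omega'$ agree at $(j+1,v)$.

\begin{lemma}\label{clean}
If $\eps$ is small enough and $D_w$ is harmless for every $w$ with $|w-v|\le10$, then $\dd A_{j+1}(v)=G(v)$.
\end{lemma}

\begin{proof}
For $|w-v|\le10$ set $\Sigma_w:=W_w\cap\supp D_w$. These are $441$ sets, each of which is empty or has diameter at most $80$. Let $\Sigma$ be their union. The clusters of $\Sigma$ have diameter at most $r_2$.

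A point within distance $6M$ of $Mv$ belongs only to windows $W_w$ with $|w-v|\le10$. In this region, $\Delta$ and $\supp n$ are therefore contained in $\Sigma$. It follows that all clusters of $\Delta$ and of $\supp n$ which come within distance $11M/2$ of $Mv$ have diameter at most $r_2$.

Merge the sets $\Sigma_w$ which intersect, repeatedly. This splits $\Sigma$ into disjoint \emph{groups} of diameter at most $r_1$. We claim that $\sum_{x\in\Gamma}n(x)=0$ for every group $\Gamma$ which comes within distance $5M$ of $Mv$.

The set $\Gamma\cap\Delta$ lies in a single cluster of $\Delta$, so that $w_\Delta$ takes a single value $w$ on it. If $\Gamma\cap\Delta$ is empty, let $w$ be any index such that $[w]$ meets $\Gamma$. In both cases $|w-v|\le10$, and $\Gamma$ lies in $W_w$ at distance at least $M$ from its complement. Outside $\Delta$ all guesses coincide, hence $F=F_w$ and $n=D_w$ on the whole of $\Gamma$. If $D_w$ does not vanish on $\Gamma$, then it satisfies \eqref{harmless}, and its support is $\Sigma_w$, which is contained in $\Gamma$. This proves the claim.

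Every cluster of $\supp n$ which meets $P_{v'}$, for some $v'$ with $|v'-v|\le3$, is a union of sets $\Gamma\cap\supp n$. It thus has total charge zero, and it is contained in $P_{v'}$. In particular $N(v)=0$. There are at most $441\cdot81^2$ points in these clusters, and $|n|\le\eps M$ at each of them. By neutrality and the regularity of the weights $\phi$, the corresponding functions \eqref{dip} are bounded by $C\eps$, and so are the forms $\gamma_{v'}$. For $\eps$ small, the reduction modulo $2\pi$ has no effect on the edges of $v$.
\end{proof}

\subsection{Closing the induction}

We set
$$U_{j+1}(v):=125\sum_{|w-v|\le10}\bar V_w .$$
This field is $(j+1)$-local. By \eqref{EV}, its expectation is at most $125\cdot441\cdot2\cdot10^{-6}\,b_j\le b_{j+1}$. This is (c).

The form $\tilde c$ is bounded by $\pi$. It vanishes on the edges of $v$ unless $D_w\not\equiv0$ for some $w$ with $|w-v|\le10$. By \eqref{bad}, \eqref{EV} and Markov's inequality, this event has probability at most $M^3b_j$. This is (a).

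Finally, assume that $\omega$ and $\omega'$ agree at $(j+1,v)$. They then give the same $\cO_w$ for $|w-v|\le10$. By \eqref{integer}, $q:=(\dd A_{j+1}(v)-\dd A'_{j+1}(v))/2\pi$ is an integer. Set
$$\Pi:=\Big(\sum_{|w-v|\le10}\bar V_w\Big)\Big(\sum_{|w-v|\le10}\bar V'_w\Big).$$
If $q\neq0$, the hypothesis of Lemma \ref{clean} fails for $\omega$ or for $\omega'$, and \eqref{bad} gives $\Pi\ge1$. With $D:=(\dd A-\dd A')/2\pi$, the bound $|\tilde c-\tilde c'|\le2\pi$ and Lemma \ref{cost}(iii) then yield
$$|q|\le|\cA D(v)|+4\le5\,\Pi^{1/6}.$$
Hence $q^6\le5^6\,\Pi=U_{j+1}(v)U'_{j+1}(v)$. This is (b), and the proof of Proposition \ref{RG} is complete. \qed

\appendix

\section{Estimates on likelihood ratios and vortex fields}\label{app}

\subsection{Proof of Lemma \ref{taylor}}

Since $(\log p)''$ is bounded, Taylor's formula gives
\begin{equation}\label{baretaylor}
\prod_{e\in E(B)}\frac{p(\xi_e-a_e)}{p(\xi_e)}=\exp\big(\langle s,a\rangle+O(\|a\|^2)\big),
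\end{equation}
with a deterministic bound on the error. The left-hand side has expectation one, hence $\E[e^{\langle s,a\rangle}]\le e^{C\|a\|^2}$ for all $a$. In particular $\|\langle s,a\rangle\|_k\le C\|a\|$.

Using $|e^t-1-t|\le t^2e^{|t|}$ and H\"older's inequality, we see that for $\|a\|\le A$ the quantity \eqref{baretaylor} differs from $1+\langle s,a\rangle$ by at most $C\|a\|^2$ in $L^k$. Both bounds are preserved by the conditional expectation in \eqref{defL}. \qed

\subsection{Proof of Lemma \ref{vortex}}

We identify the cores with their centers and work in the continuum square $[0,L]^2$. Consider the vector field $\mathsf a_0:=\sum_in_i\nabla\arg(\cdot-x_i)$. Its circulation along $\partial\Lambda_L$ is $\sum_jt_j$. Hence there is a continuous function $\psi$ on $\partial\Lambda_L$, with $\psi(0)=0$, such that the tangential component of $\mathsf a_0+\nabla\psi$ equals $t_j/L$ on the $j$-th side. Since the cores are far from the boundary, the $k$-th derivative of $\psi$ along each side is $O(L^{-k})$ for $k\le2$.

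We extend $\psi$ to the square as follows. We add the linear interpolation between the two vertical sides and the one between the two horizontal sides, and we subtract the bilinear interpolation of the four corner values. The extension has the prescribed boundary values, and its derivatives of order $k\le2$ are $O(L^{-k})$.

Let $a_e$ be the integral of $\mathsf a:=\mathsf a_0+\nabla\psi$ along the edge $e$. Then (i) holds, and $|a_e|\le C$. If $r_B\le2\ell$, we take $h_B=0$, and \eqref{hB} is clear. Otherwise we let $h_B$ be the value of $\mathsf a$ at the center of $B$. As $\ell\ge2$, this center is at distance at least $r_B(x_i)$ from $x_i$, which gives the first bound in \eqref{hB}. The second one follows from $|\nabla\mathsf a|\le Cr_B^{-2}$ on $B$. \qed

\end{document}
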